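\documentclass[11pt,a4paper,leqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=3cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newcommand{\CC}{\mathbf C}
\newcommand{\ZZ}{\mathbf Z}
\newcommand{\PP}{\mathbf P}
\newcommand{\ee}{\mathbf e}
\newcommand{\dd}{\mathrm d}
\newcommand{\cX}{\mathcal X}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\cO}{\mathcal O}
\DeclareMathOperator{\Bs}{Bs}

\title{Base loci of general polarized abelian varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the base scheme of a general polarization of any type on a complex abelian variety is smooth and of the expected dimension, apart from finitely many two-torsion points for the types $(1,\dots,1,2,\dots,2)$. This determines, in every dimension, the types for which a general polarization is globally generated. As an application, we describe the intersection of the translates of a very general theta divisor by an arbitrary finite subgroup.
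\end{abstract}

\maketitle

\section{Introduction}

Let $L$ be an ample line bundle of type $\delta=(d_1,\dots,d_g)$ on an abelian variety $A$ of dimension $g$. The base scheme $\Bs|L|$ is the intersection of $d=d_1\cdots d_g$ ample divisors, so its \emph{expected dimension} is $g-d$. In particular $L$ can be globally generated only if $d>g$. By Lefschetz's theorem $L$ is globally generated when $d_1\geq 2$. For $d_1=1$ the answer depends on the moduli of $(A,L)$, and it is a classical problem to decide for which types the general pair is globally generated. Numerical expectations alone do not give the answer: if $\delta=(1,\dots,1,2,\dots,2)$ and $d_1=1$, then all the theta functions are even, and this forces base points however large $d$ is. We say that $\delta$ is of \emph{Kummer type} if all its entries are at most $2$.

Threefolds were studied by Birkenhake--Lange--Ramanan \cite{BLR}, and the type $(1,2,\dots,2)$ by Nagaraj--Ramanan \cite{NR}. Debarre--Hulek--Spandaw proved that the general base locus has the expected dimension for the types $(1,\dots,1,d)$ \cite[Proposition 2 and Remarks 3]{DHS}. They also observed that, for an arbitrary type with $d=g+1$, the pairs having a base point form either a divisor or the whole moduli space. For other types there are sufficient conditions for global generation, see \cite{FG} and \cite{Ito}, but to our knowledge no classification was available.

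The scheme structure has been studied more recently. Pareschi \cite{Pa} bounded the log canonical threshold of the base ideal. Huang--Jiang \cite{HJ} and Meng--Popa \cite{MP} proved Debarre's conjecture that $\Bs|L|$ is generically reduced along its components of codimension two, and \cite{HJ} contains a nonreduced example in codimension three. These results concern arbitrary pairs $(A,L)$.

In this paper we treat only general pairs, and for them we solve the problem in all dimensions and for all types.

\begin{thm}\label{main}
Let $(A,L)$ be a general polarized abelian variety of dimension $g$ and type $\delta$, and let $d=h^0(A,L)$.
\begin{enumerate}
\item If $d>g$ and $\delta$ is not of Kummer type, then $L$ is globally generated.
\item If $d>g$ and $\delta$ is of Kummer type, say $d=2^r$, then $\Bs|L|$ consists of exactly $2^{g+r-1}(2^{g-r}-1)$ reduced points.
\item If $d\leq g$, then $\Bs|L|$ is smooth of pure dimension $g-d$.
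\end{enumerate}
\end{thm}

Thus a general polarization with $d_1=1$ is globally generated if and only if $d>g$ and $d_g\geq 3$. In particular, for $d=g+1$ the pairs with a base point fill the moduli space precisely when $\delta$ is of Kummer type and $g\geq 3$.

The proof is by induction on the number of entries of $\delta$ equal to $1$. We use Mumford's rank one degenerations \cite{Mu}; degenerations were already applied to this problem in \cite{DHS}. When $A$ degenerates to an extension of an abelian variety $B$ by $\CC^*$, its image in $\PP^{d-1}$ degenerates to the scroll of the lines joining the images of $z$ and $z+b$, where $z$ varies in $B$ and $b\in B$ is a free parameter. For general $b$, base points can then be controlled provided the map defined on $B$ has the smallest possible degree. The main point is that this last property is inherited by $A$. The trisecant lemma proves it up to a factor of two, and the theta group removes this factor. Smoothness is propagated by Sard's theorem.

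In the last section we pass to a principal polarization by an isogeny, and we determine the theta-duals, in the sense of Pareschi--Popa \cite{PP}, of all the finite subgroups of a very general principally polarized abelian variety.

\subsection*{Notation}
We work over $\CC$ and write $\ee(x)=\exp(2\pi i x)$. We denote by $t_x$ the translation by $x$, by $K(L)\simeq(\ZZ^g/\delta\ZZ^g)^2$ the group of the points $x$ with $t_x^*L\simeq L$, and by $\varphi_L:A\smallsetminus \Bs|L|\to\PP^{d-1}$ the map defined by $|L|$. Its \emph{degree} is its degree onto its image. The moduli space of polarized abelian varieties of type $\delta$ is irreducible; \emph{general} means outside a proper closed subset of it, and \emph{very general} means outside countably many such subsets. A set of negative dimension is empty.

\section{Background Material}

\subsection{Theta functions}
We identify a type $\delta=(d_1,\dots,d_n)$ with a diagonal matrix. For $\tau$ in the Siegel space, $B=\CC^n/(\tau\ZZ^n+\delta\ZZ^n)$ carries a line bundle $M$ of type $\delta$ whose sections have the basis
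\[
\theta_k(z)=\sum_{m\in k+\ZZ^n}\ee\big(\tfrac12\, m\cdot\tau m+m\cdot z\big),\qquad k\in\delta^{-1}\ZZ^n/\ZZ^n .
\]
We collect them in a map $\theta:\CC^n\to\CC^d$, and we use the same letter for a point of $B$ and a lift of it to $\CC^n$.

The group $K(M)$ acts on $\PP^{d-1}$, and $\varphi_M$ is equivariant. This action is faithful and preserves no nonempty proper linear subspace \cite[Chapter 6]{BL}. If $(B,M)$ is very general, then $\mathrm{End}(B)=\ZZ$. If moreover $d_1=1$, then $M$ generates the N\'eron--Severi group, so that every member of $|M|$ is a prime divisor.

\begin{lem}\label{forced}
If $\delta$ is of Kummer type and $d=2^r$, then $\theta(-z)=\theta(z)$, and $\Bs|M|$ contains at least $2^{n+r-1}(2^{n-r}-1)$ two-torsion points.
\end{lem}

\begin{proof}
We have $\theta_k(-z)=\theta_{-k}(z)$ and $2k\in\ZZ^n$, whence the first assertion. For $m,l\in\{0,1\}^n$, the value of $\theta_k$ at $\frac12(\tau m+\delta l)$ is a multiple of the theta constant with half-integral characteristic $(k+\frac12m,\frac12\delta l)$. It vanishes when $(2k+m)\cdot\delta l$ is odd. This integer is congruent to $\sum_{i\leq n-r}m_il_i$ modulo $2$ for every $k$, and the latter sum is odd for $4^r\cdot2^{n-r-1}(2^{n-r}-1)$ pairs $(m,l)$.
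\end{proof}

\subsection{Rank one degenerations}\label{deg}
Fix $(B,M)$ as above and $b\in\CC^n$. The period matrix $\left(\begin{smallmatrix}\sigma&{}^tb\\ b&\tau\end{smallmatrix}\right)$, with $\mathrm{Im}\,\sigma\gg0$, defines a polarized abelian variety $(X_q,L_q)$ of dimension $n+1$ and type $(1,\delta)$, where $q=\ee(\sigma)$. Its vector of theta functions is
\[
\sum_{j\in\ZZ}\ee\big(\tfrac12j^2\sigma+jz_0\big)\,\theta(z+jb).
\]
In the coordinates $t=\ee(z_0+\frac12\sigma)$ and $u=q/t$ it becomes
\begin{equation}\label{F}
F(z,t,u)=\theta(z)+\sum_{j\geq1}(tu)^{j(j-1)/2}\big(t^j\,\theta(z+jb)+u^j\,\theta(z-jb)\big).
\end{equation}

The varieties $X_q$ are the fibers over $q\neq0$ of a proper map $q:\cX\to\Delta$ from a complex manifold to a small disc. This is the family of \cite[\S1]{Mu} for principal polarizations; in general one takes the \'etale cover of it obtained by replacing the periods $\ZZ^n$ with $\delta\ZZ^n$. The central fiber $X_0$ is the disjoint union of a $\CC^*$-bundle $G$ over $B$ and of a copy of $B$. It has the following description.

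\begin{itemize}
\item Near a point of $B$, the functions $(z,t,u)$ are coordinates on $\cX$, with $q=tu$ and $B=\{t=u=0\}$.
\item Near a point of $G$, the functions $(z,t,q)$ are coordinates on $\cX$, with $t\neq0$.
\end{itemize}

The line bundles $L_q$ extend to $\cX$, and the components of $F$ are global sections of the extension. We denote by $\cZ\subset\cX$ their zero scheme, so that $\cZ\cap X_q=\Bs|L_q|$ for $q\ne0$. By \eqref{F},
\begin{equation}\label{F0}
F|_B=\theta(z),\qquad F|_G=\theta(z)+t\,\theta(z+b).
\end{equation}

All the properties of polarized abelian varieties that we are going to establish are constructible in moduli. To prove one of them for the general pair of type $(1,\delta)$, it is therefore enough to prove it for $(X_q,L_q)$, where $\tau$ is very general, $b$ lies outside a set of measure zero, and $q$ is sufficiently small (depending on $\tau$ and $b$) and outside a countable set. Indeed, these period matrices are not contained in a proper analytic subset of the Siegel space. Discarding further such $b$ and $q$, we may always assume that $\mathrm{End}(X_q)=\ZZ$.

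\subsection{The map defined by a polarization}
We need two facts on $\varphi_M$ which remain true in the presence of isolated base points.

\begin{lem}\label{fibers}
Let $(B,M)$ be very general of dimension $n<d$, and suppose that $\Bs|M|$ is finite and reduced, possibly empty. Let $Y$ be the closure of the image of $\varphi=\varphi_M$. Then $\dim Y=n$, the fibers of $\varphi$ have dimension at most one, and those of dimension one lie over a closed subset $Y_1\subset Y$ of dimension at most $n-3$. In particular, for every closed subset $Y'\subsetneq Y$,
\begin{equation}\label{pairs}
\dim\{(z,z')\mid \varphi(z)=\varphi(z')\in Y'\}<n .
\end{equation}
\end{lem}

\begin{proof}
If there are no base points, then $\varphi$ is finite and everything is clear. Otherwise $d_1=1$ and $n\geq2$. The blow-up of the base points resolves $\varphi$ to a morphism $\psi$, which maps the exceptional divisor $E_x$ over a base point $x$ isomorphically onto a linear subspace $\Pi_x\subsetneq\PP^{d-1}$ of dimension $n-1$. Since $Y$ is irreducible, spans $\PP^{d-1}$ and contains $\Pi_x$, it has dimension $n$. The closure of a fiber of $\varphi$ meets a general member of $|M|$ only in base points. As $M$ is ample, the fiber has dimension at most one.

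It remains to show that there is no prime divisor $D\subset B$ whose strict transform $\widetilde D$ satisfies $\dim\psi(\widetilde D)\leq n-2$. Such a $D$ would be covered by contracted curves. Each of them contains a base point, by ampleness, so $\psi(\widetilde D)$ lies in some $\Pi_x$. Hence $D$ is contained in a member of $|M|$, and it equals this member because the latter is prime. Consequently $D$ contains \emph{every} base point $x$. For each $x$, the set $\psi(\widetilde D\cap E_x)\subset\Pi_x$ has dimension $n-2$, so it coincides with $\psi(\widetilde D)$. Thus $\bigcap_x\Pi_x$ is a nonempty proper linear subspace invariant under $K(M)$, a contradiction.

Finally, the pairs in \eqref{pairs} which lie over $Y'\smallsetminus Y_1$ form a set of dimension at most $n-1$, and those over $Y_1$ a set of dimension at most $(n-3)+2$.
\end{proof}

\begin{lem}\label{invol}
Let $(A,L)$ be a polarized abelian variety of dimension $g\geq2$ such that $\mathrm{End}(A)=\ZZ$, the scheme $\Bs|L|$ is finite, and $\varphi=\varphi_L$ is generically finite.
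\begin{enumerate}
\item If $L$ is not of Kummer type, then $\deg\varphi\neq2$.
\item If $L$ is of Kummer type and $g\geq3$, then $\deg\varphi$ is even and different from $4$.
\end{enumerate}
\end{lem}

\begin{proof}
Every birational self-map of $A$ has the form $x\mapsto c\pm x$. If $\varphi\circ t_c=\varphi$, then $c\in K(L)$ because $|L|$ has no fixed component, and then $c=0$ because $K(L)$ acts faithfully on $\PP^{d-1}$.

(1) If $\deg\varphi=2$, the covering involution must therefore be a reflection $\iota(x)=c-x$. Let $\kappa\in K(L)$ act on $\PP^{d-1}$ by $P_\kappa$. Since $\iota\, t_\kappa\,\iota=t_{-\kappa}$, we get
\[
\varphi\, t_{-\kappa}=\varphi\, t_\kappa\,\iota=P_\kappa\,\varphi\,\iota=P_\kappa\,\varphi=\varphi\, t_\kappa .
\]
Hence $2\kappa=0$ for every $\kappa\in K(L)$, which means that $L$ is of Kummer type.

(2) After a translation, $\varphi$ factors through $Q=A/\pm1$ by Lemma \ref{forced}. If $\deg\varphi=4$, it is invariant under a nontrivial birational involution of $Q$. For $g\geq3$ the variety $Q$ has terminal quotient singularities and numerically trivial canonical class. Hence the involution is an isomorphism between two smooth open subsets of $Q$ whose complements have codimension at least two \cite[Corollary 3.54]{KM}. Their fundamental group is $\pi_1(A)\rtimes\{\pm1\}$, in which $\pi_1(A)$ consists of the identity and of the elements of infinite order. So the involution lifts to a birational self-map of $A$, different from $\pm1$, which preserves $\varphi$. Composing it with $-1$ if necessary, we obtain a nontrivial translation preserving $\varphi$. This is impossible.
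\end{proof}

\section{Proof of the main theorem}

For $d=1$, Theorem \ref{main} is the smoothness of a general theta divisor, due to Andreotti--Mayer \cite{AM}. We may therefore fix integers $2\leq e_1\mid\dots\mid e_r$, with $r\geq1$ and product $d$, and consider for $n\geq r$ the type
\[
\delta_n=(1,\dots,1,e_1,\dots,e_r)
\]
of length $n$. Note that $r\leq d-1$. In the \emph{Kummer case} $e_r=2$ we set $\varepsilon=2$ and $N_n=2^{n+r-1}(2^{n-r}-1)$, so that
\begin{equation}\label{rec}
N_r=0,\qquad N_{n+1}=4^n+2N_n .
\end{equation}
Otherwise we set $\varepsilon=1$ and $N_n=0$. Theorem \ref{main} is contained in the following statement, whose second item is needed for the induction.

\begin{prop}\label{tech}
Let $(B,M)$ be general of type $\delta_n$.
\begin{itemize}
\item[$(\mathrm a_n)$] If $n\leq d-1$, then $\Bs|M|$ consists of $N_n$ reduced points.
\item[$(\mathrm b_n)$] If $n\leq d-2$, then $\varphi_M$ is generically finite of degree $\varepsilon$.
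\item[$(\mathrm c_n)$] If $n\geq d$, then $\Bs|M|$ is smooth of pure dimension $n-d$.
\end{itemize}
\end{prop}

The case $n=r$ is classical \cite[Chapter 4]{BL}. Indeed $M=M_0^{\otimes e_1}$ with $M_0$ ample, so $M$ is globally generated, and it is very ample if $e_1\geq3$. Suppose that $e_1=2$ and $r\leq d-2$; then $r\geq2$, and we may take $B$ simple. If $e_r>2$, then $|M_0|$ has no fixed component by the Decomposition Theorem, and $M$ is very ample by Ohbuchi's theorem. If $e_r=2$, then $\varphi_M$ embeds the Kummer variety of $B$.

From now on $(B,M)$ is very general of type $\delta_n$, we write $\varphi=\varphi_M$, and $Y$ is the closure of its image. We use the degeneration $\cX$ of \S\ref{deg}.

\subsection{Case 1: When $d>g$ (proof of Theorem \ref{main} (1) and (2))}
We begin by describing what becomes of the base points of $M$.

\begin{lem}\label{boundary}
Suppose that $n\leq d-1$ and that $(\mathrm a_n)$ holds. Let $b$ be general and let $z\in\Bs|M|\subset X_0$. Then $\dd F$ has rank $n+1$ at $z$. On any smooth germ of curve in $\cX$ tangent to its kernel, the function $q$ vanishes to order exactly two at $z$.
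\end{lem}

\begin{proof}
We are in the Kummer case, and $z$ is a two-torsion point by Lemma \ref{forced}. In the coordinates $(z,t,u)$ we have
\[
\dd F=\big(\dd\theta(z),\ \theta(z+b),\ \theta(z-b)\big).
\]
The first block has rank $n$, because $\Bs|M|$ is finite and reduced. Since the values of $\theta$ span $\CC^d$ and $d>n$, the vector $\theta(z+b)$ is not in its image for general $b$. As $\theta$ is even and $2z$ is a period, $\theta(z-b)=\theta(-z+b)=c\,\theta(z+b)$ for some $c\neq0$. Hence the kernel of $\dd F$ is the line $\dd z=\dd t+c\,\dd u=0$. The lemma follows, since $q=tu$.
\end{proof}

\begin{lem}\label{stepa}
If $n\leq d-2$, then $(\mathrm a_n)$ and $(\mathrm b_n)$ imply $(\mathrm a_{n+1})$. Moreover, for general $b$ and after shrinking $\Delta$, the scheme $\cZ$ is either empty or a smooth curve, finite over $\Delta$.
\end{lem}

\begin{proof}
By $(\mathrm b_n)$, over a dense open subset of $Y$ the fiber of $\varphi$ through $z$ is $\{z\}$ if $\varepsilon=1$, and $\{z,-z\}$ if $\varepsilon=2$. By \eqref{pairs}, a general $b\in B$ is not the difference of two points in one of the remaining fibers. Nor is it the difference of two base points. Therefore, by \eqref{F0}, the set $\cZ\cap G$ is empty if $\varepsilon=1$. In this case $\cZ\cap B=\Bs|M|$ is empty as well, and we conclude by properness.

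In the Kummer case, $\cZ\cap G$ consists of one point over each of the $4^n$ solutions $z\in B$ of $2z+b=0$. As $b$ is general, $\varphi$ is an immersion at these solutions. For $x\in\CC^n$ we have $\theta(z+x+b)=\rho(x)\,\theta(z-x)$, where $\rho$ is a nowhere vanishing function. Hence, in the local coordinates $x$ and $t'=\rho(x)t$,
\[
F|_G=\theta(z+x)+t'\,\theta(z-x).
\]
At the zero $(x,t')=(0,-1)$ the differential is $(2\,\dd\theta(z),\theta(z))$, of rank $n+1$. Thus near each of these $4^n$ points $\cZ$ is contained in a smooth germ of curve which has degree one over $\Delta$. By Lemma \ref{boundary}, near each of the $N_n$ points of $\cZ\cap B$ it is contained in a smooth germ of curve which has degree two over $\Delta$.

By properness and \eqref{rec}, for small $q\neq0$ the scheme $\Bs|L_q|$ has length at most $N_{n+1}$. On the other hand, it has at least $N_{n+1}$ points by Lemma \ref{forced}. This proves $(\mathrm a_{n+1})$, and it also shows that $\cZ$ coincides with each of the above germs.
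\end{proof}

\begin{lem}\label{stepb}
If $n\leq d-3$, then $(\mathrm a_n)$ and $(\mathrm b_n)$ imply $(\mathrm b_{n+1})$.
\end{lem}

\begin{proof}
In the Kummer case the inequality $r\leq n\leq 2^r-3$ gives $n\geq3$. Thus $Y$ is birational either to $B$, or to $B/\pm1$ with $n\geq3$. In both cases it is not uniruled.

Let $b$ be general and let $\widetilde\cX$ be the blow-up of $\cX$ along $\cZ$. Then $F$ defines a holomorphic map $\Phi:\widetilde\cX\to\PP^{d-1}$. Choose a general $z\in B$ and set $y=\varphi(z)$. We claim that the only points over $X_0$ which are mapped to $y$ are the $\varepsilon$ points of $\varphi^{-1}(y)\subset B$.

By Lemma \ref{stepa}, the exceptional locus over $X_0$ is mapped into finitely many linear spaces of dimension $n$. They do not contain $Y$, hence they do not contain $y$. Next, by the proof of that lemma, there are only finitely many $w\in B$ such that $\theta(w)$ and $\theta(w+b)$ are linearly dependent. The fibers of $G$ over them are contracted to finitely many points, again different from $y$. If a point of $G$ over any other $w$ is mapped to $y$, then by \eqref{F0} the points $y$, $\varphi(w)$, $\varphi(w+b)$ are distinct and collinear.

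To exclude this, consider
\[
S_y=\{(y',y'')\in Y\times Y\mid y,\ y',\ y''\text{ are distinct and collinear}\}.
\]
No line through $y$ lies in $Y$, so both projections $S_y\to Y$ have finite fibers. Since $Y$ is nondegenerate of codimension at least two, the trisecant lemma says that a general secant line meets $Y$ in only two points. So the projections are not dominant, and $\dim S_y\leq n-1$. With the notation of Lemma \ref{fibers}, the pairs in $S_y$ with an entry in $Y_1$ form a set of dimension at most $n-3$. It follows from that lemma that
\[
\dim(\varphi\times\varphi)^{-1}(S_y)\leq n-1 .
\]
Consequently, for general $(z,b)$, this set contains no pair $(w,w+b)$. The claim is proved.

Let $p$ be one of the $\varepsilon$ points of $\varphi^{-1}(y)$. The differential of $\Phi$ is injective on each of the two branches $\{u=0\}$ and $\{t=0\}$ of $X_0$ at $p$. Indeed, $(p,p+b)$ and $(p,p-b)$ are general pairs of points of $B$, so both matrices $(\theta(p),\dd\theta(p),\theta(p\pm b))$ have rank $n+2$. If $\lambda:(\PP^{d-1},y)\to(\CC^{n+1},0)$ is a general linear projection, then $\lambda\circ\Phi$ is a local isomorphism on both branches. The germ
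\[
(\lambda\circ\Phi,\,q):(\cX,p)\longrightarrow(\CC^{n+2},0)
\]
is therefore finite, and flat of degree two.

Since $\widetilde\cX\to\Delta$ is proper, the claim shows that $(\Phi,q)^{-1}$ of a small neighborhood of $(y,0)$ lies in arbitrarily small neighborhoods of the points $p$. Hence, for small $q\neq0$, the map $\varphi_{L_q}$ takes values near $y$, and it takes each of them at most $2\varepsilon$ times. So it is generically finite of degree at most $2\varepsilon$. By Lemma \ref{invol} its degree is $\varepsilon$.
\end{proof}

Starting from $n=r$, Lemmas \ref{stepa} and \ref{stepb} prove $(\mathrm a_n)$ for all $n\leq d-1$ and $(\mathrm b_n)$ for all $n\leq d-2$.

\subsection{Case 2: When $d\leq g$ (proof of Theorem \ref{main} (3))}
Let $n\geq d-1$. If $n=d-1$ we know $(\mathrm a_n)$, and if $n\geq d$ we assume $(\mathrm c_n)$. We have to prove $(\mathrm c_{n+1})$. We call a point $z\notin\Bs|M|$ \emph{critical} if $\varphi$ is not a submersion to $\PP^{d-1}$ at $z$, that is, if $(\theta(z),\dd\theta(z))$ has rank less than $d$.

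\begin{lem}\label{crit}
The set $P$ of the pairs $(z,z')$ of critical points with $\varphi(z)=\varphi(z')$ has dimension less than $n$.
\end{lem}

\begin{proof}
By generic smoothness, the critical values lie in a closed subset of $\PP^{d-1}$ of dimension at most $d-2$. If $n=d-1$, we conclude by \eqref{pairs}.

If $n\geq d$, it suffices to show that each fiber of $\varphi$ contains finitely many critical points. Choose a basis $s_1,\dots,s_d$ of $H^0(B,M)$ such that the fiber is $\{s_1=\dots=s_{d-1}=0,\ s_d\neq0\}$. Its critical points lie in the closed subset $\Sigma\subset B$ where $s_1,\dots,s_{d-1}$ vanish and have linearly dependent differentials. By $(\mathrm c_n)$, the differentials of $s_1,\dots,s_d$ are independent at every base point. Hence $\Sigma$ does not meet the ample divisor $\{s_d=0\}$, and so it is finite.
\end{proof}

Consider now the map
\[
\Psi:\CC^n\times\CC^n\times\CC^*\longrightarrow\CC^d,\qquad \Psi(z,z',t)=\theta(z)+t\,\theta(z').
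\]
At a zero of $\Psi$ there are two possibilities. If $z$ is not a base point, then neither is $z'$, and $\varphi(z)=\varphi(z')$. In this case $\Psi$ is a submersion unless $(z,z')\in P$. If $z$ is a base point, then so is $z'$. In this case $\Psi$ is a submersion when $n\geq d$, by $(\mathrm c_n)$, while for $n=d-1$ there are only finitely many such pairs in $B\times B$.

By Lemma \ref{crit}, there is therefore a Zariski dense open subset of $B$ such that $\Psi$ is a submersion at all its zeros with $z'-z$ in this subset. These zeros form a manifold, and we apply Sard's theorem to the function $z'-z$ on it. We find that, for almost all $b$, the map
\[
(z,t)\longmapsto\theta(z)+t\,\theta(z+b)
\]
is a submersion at each of its zeros. Fix such a $b$; if $n=d-1$, we also require that Lemma \ref{boundary} applies to it.

We check that near every point of $\cZ\cap X_0$ the schemes $\cZ\cap X_q$, for $q\neq0$, are smooth of codimension $d$ in $X_q$. At a point of $G$ this follows from the choice of $b$ and \eqref{F0}. At a point of $B$, if $n\geq d$, the derivative of $F$ in the variables $z$ has rank $d$ by $(\mathrm c_n)$, and these directions are tangent to the fibers of $q=tu$. At a point of $B$, if $n=d-1$, Lemma \ref{boundary} shows that $\dd F$ has rank $d$, and that $\cZ$ is a smooth curve on which $q$ has a double zero. So it meets the nearby fibers in two reduced points.

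By properness, $\Bs|L_q|$ is smooth of pure dimension $n+1-d$ for small $q\ne0$. It is nonempty because it is the intersection of $d\leq n+1$ ample divisors. This proves $(\mathrm c_{n+1})$, and completes the proof of Proposition \ref{tech} and of Theorem \ref{main}. \qed

\section{An application}

Let $(X,\Theta)$ be a principally polarized abelian variety. The \emph{theta-dual} of a subscheme of $X$ parametrizes the translates of $\Theta$ which contain it \cite{PP}. For a finite subgroup $H\subset X$ and a symmetric $\Theta$, it is the scheme
\[
V(H)=\bigcap_{h\in H}(\Theta+h).
\]

\begin{thm}
Let $(X,\Theta)$ be a very general principally polarized abelian variety of dimension $g$, and let $H\subset X$ be any finite subgroup, of order $d$.
\begin{enumerate}
\item If $d\leq g$, then $V(H)$ is smooth of pure dimension $g-d$.
\item If $d>g$, then $V(H)$ is empty, unless $H$ is a subgroup of $X[2]$ which is isotropic for the Weil pairing. In the latter case, if $d=2^r$, then $V(H)$ consists of $2^{g-1}(2^{g-r}-1)$ reduced points.
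\end{enumerate}
\end{thm}

\begin{proof}
Write $X=\CC^g/\Lambda$ and $H=\Lambda'/\Lambda$. Let $E$ be the alternating form of $\Theta$, and let $\Lambda''\subset\Lambda$ be the dual lattice of $\Lambda'$ with respect to $E$. Consider the isogeny $\pi:A=\CC^g/\Lambda''\to X$, of degree $d$, and set $L=\pi^*\cO_X(\Theta)$. The kernel of the dual isogeny is identified with $H$ by the polarization, so that
\[
\pi_*L\simeq\bigoplus_{h\in H}\cO_X(\Theta+h).
\]
It follows that $\Bs|L|=\pi^{-1}(V(H))$ as schemes.

A period matrix of $(A,L)$ is obtained from one of $(X,\Theta)$ by an element of $\mathrm{Sp}_{2g}(\mathbf Q)$. As this group is countable and $X$ is very general, Theorem \ref{main} applies to $(A,L)$ for every $H$. Finally $K(L)=\Lambda'/\Lambda''$, so $L$ is of Kummer type if and only if $2E(\Lambda',\Lambda')\subset\ZZ$. This says precisely that $H$ is an isotropic subgroup of $X[2]$. The theorem follows, because $\pi$ is \'etale of degree $d$.
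\end{proof}

\end{document}
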